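# The dimension of the escaping set is not a quasiconformal invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an entire function with three singular values on whose quasiconformal equivalence class the Hausdorff dimension of the escaping set takes every value in $[1,2)$. For each function in the class, this dimension equals that of the limit set of an associated quasi-Fuchsian group. This answers a question of Rempe and Stallard. We deduce that every $d\in(1,2)$ is the dimension of a Julia set in the Speiser class, a problem left open by Albrecht and Bishop. We also answer the other question of Rempe and Stallard: in the Eremenko–Lyubich class, the eventual dimension always equals the dimension of the escaping set.

## 1. Introduction

For a transcendental entire function $f$, let $J(f)$ be the Julia set and $I(f)=\{z:f^n(z)\to\infty\}$ the escaping set. The classes $\mathcal B$ and $\mathcal S$ consist of those $f$ whose set of finite singular values is bounded, respectively finite. For $f\in\mathcal B$ we have $I(f)\subset J(f)$ [EL]. We write $\dim$ for Hausdorff dimension.

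Functions $f,g$ are *quasiconformally equivalent* if $\psi\circ f=g\circ\Phi$ for quasiconformal homeomorphisms $\psi,\Phi$ of $\mathbb C$. They are *affinely equivalent* if $\psi,\Phi$ can be taken affine. Quasiconformal equivalence classes are the natural parameter spaces of transcendental dynamics.

Rempe and Stallard [RS, Theorem 1.3] proved that affinely equivalent functions in $\mathcal B$ have escaping sets of equal dimension. They defined the *eventual dimension*
$$\operatorname{edim}f=\inf_{R>0}\dim\{z\in J(f):|f^n(z)|\ge R\text{ for all }n\ge1\},$$
proved that $\dim I(f)\le\operatorname{edim}f$ in $\mathcal B$, and asked two questions.

* Is $\dim I(f)$ invariant under quasiconformal equivalence in $\mathcal B$? ([RS, Question 1.7]; also raised in [BKS, §5].)
* Is there $f\in\mathcal B$ with $\operatorname{edim}f\ne\dim I(f)$? ([RS, Question 1.6].)

**Previous results.** Invariance holds when the dimension is $2$ [RS]. Aspenberg and Cui [AC] showed that it fails for meromorphic functions with poles. De Zotti and Rempe [DR] showed that the eventual *hyperbolic* dimension is not invariant in $\mathcal B$. Their examples have finite order, and hence escaping sets of dimension $2$.

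Stallard [S1, S2] proved that the dimensions of Julia sets in $\mathcal B$ fill exactly $(1,2]$. In $\mathcal S$, Albrecht and Bishop [AB] obtained Julia sets of dimension arbitrarily close to $1$, and left open whether every value in $(1,2)$ occurs. Recently Fu and Su [FS] realized every $d\in[1,2]$ as $\dim I(f_d)$ with $f_d\in\mathcal S$, constructing a separate function for each $d$.

**New results.**

**Theorem 1.** *There is an entire function $f$ with exactly three singular values such that*
$$\{\dim I(g): g\text{ is quasiconformally equivalent to }f\}=[1,2).$$

Theorem 6 below gives an exact formula for these dimensions. Three singular values is optimal, since with at most two, quasiconformal equivalence implies affine equivalence.

**Theorem 2.** *For every $d\in(1,2)$ there is a hyperbolic function $g$ in this class with $\dim J(g)=d$. Hence $\{\dim J(g):g\in\mathcal S\}=(1,2]$.*

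**Theorem 3.** *Every $f\in\mathcal B$ satisfies $\operatorname{edim}f=\dim I(f)$.*

**Method.** The starting point is Mayer's idea [M] that a tract boundary can look fractal from infinity. Its integral means then outgrow the logarithmic losses in Koebe's theorem, which produces iterated function systems of large dimension arbitrarily far out. We concatenate such systems to obtain escaping points. We then use the modular function to build a thin tract whose boundary, seen from infinity, is governed by a Fuchsian group. Moving a singular value makes the group quasi-Fuchsian.

The construction uses Rademacher's path along Ford circles. The "pads" below play the role of the spikes in Bishop's quasiconformal folding, as used in [AB]. Section 5 is a length–area argument of Teichmüller–Wittich–Belinskii type.

We use freely Koebe's theorem and the standard properties of quasiconformal maps: quasisymmetry, Hölder continuity, and distortion of area and dimension [AIM].

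## 2. Criteria for the dimension of the escaping set

Let $f\in\mathcal B$. Choose $x_0\ge1$ so that $D(0,e^{x_0})$ contains $f(0)$ and the closure of the singular values. A *branch* is a holomorphic function $\varphi$ on $\{\operatorname{Re}w>x_0\}$ with $f(e^{\varphi(w)})=e^w$.

By [EL, §2], $e^\varphi$ is a conformal map onto a tract, and
$$|\varphi'(w)|\le \frac{4\pi}{\operatorname{Re}w-x_0}.\tag{1}$$
Also $\operatorname{Re}\varphi\to+\infty$ along vertical lines. If $f(e^u)=e^w$ with $\operatorname{Re}w>x_0$, a unique branch sends $w$ to $u$. Composing a branch on either side with translation by $2\pi i$ gives a branch.

Let $x\ge x_0+200$. A *chain from $w$ above $x$*, of length $p\ge1$, is a composition of branches $g=\varphi_1\circ\dots\circ\varphi_p$ such that $w,\varphi_p(w),\dots,g(w)$ all have real part at least $x$. By (1), $g$ is univalent on $D(w,50)$ with $|g'|\le10^{-p}$. It is a *loop at $w$* if $|g(w)-w|\le5$.

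**Lemma 4.** *Let $0<t\le2$. Each of the following conditions implies $\dim I(f)\ge t$.*

(a) *For all large $x$ and $M$ there are $w$ and distinct loops $g$ at $w$ above $x$, all of the same length, with $\sum|g'(w)|^t\ge M$.*

(b) *For some $b$ with $|b|>e^{x_0}$,*
$$\limsup_{R\to\infty}\ (\log R)^{-8}\sum_{f(z)=b,\ |z|\le R}|zf'(z)|^{-t}=\infty .$$

*Proof.* (a) Put $D=\overline D(w,10)$. A loop maps $D(w,20)$ into $\overline D(w,7)$. Suppose two loops of equal length satisfy $g(u)=\tilde g(\tilde u)$ with $u,\tilde u\in D$. Then $e^u=e^{\tilde u}$, and locally $\tilde g=g(\cdot+2\pi il)$ with $|l|\le3$. So each $g(D)$ meets at most six others.

We can therefore find finite families $\mathcal G_k$ of loops at points $w_k$, above levels tending to infinity, with disjoint images of $D_k=\overline D(w_k,10)$ and
$$\sum_{g\in\mathcal G_k}\inf_{D_k}|g'|^t\ge2 .$$
We may assume that $\operatorname{Re}w_k$ is large and increasing.

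Fix a branch $\varphi$. If $\operatorname{Re}u$ is large and $|\operatorname{Im}u|\le\pi$, then (1) gives $\operatorname{Re}\varphi(u)\le\frac12\operatorname{Re}u$. The points $\varphi(u+2\pi il)$, $l\ge0$, move in steps of length at most $1$, and their real parts tend to infinity. Hence, for any $u$ with large real part and any $y\ge\frac12\operatorname{Re}u$, some branch sends $u$ to a point with real part in $[y,y+1]$ and imaginary part prescribed to within $\pi$. Iterating, we obtain a chain $c_k$ from $w_{k+1}$ above $\operatorname{Re}w_k$ with $|c_k(w_{k+1})-w_k|\le5$.

Compose $n_1$ maps from $\mathcal G_1$, then $c_1$, then $n_2$ maps from $\mathcal G_2$, then $c_2$, and so on, adding each new map on the right. The nested images of the discs define a Cantor set $K$ with $\exp K\subset I(f)$. Choose each $g\in\mathcal G_k$ independently, with probability proportional to $\inf_{D_k}|g'|^t$. This gives a probability measure $m$ on $K$.

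Let $E\subset K$ have at least two points, and let $h(D_k)$ be the deepest of the nested images containing $E$. By Koebe's theorem, $\operatorname{diam}E\ge\gamma_k|h'(w_k)|$, where $\gamma_k>0$ depends only on $\mathcal G_k$. On the other hand,
$$m(E)\le 2^{-(n_1+\dots+n_{k-1})}\,|h'(w_k)|^t\prod_{i<k}\Big(\inf_{D_{i+1}}|c_i'|\Big)^{-t}.$$
If the $n_k$ are large enough, $m(E)\lesssim(\operatorname{diam}E)^t$ for all $E$. Thus $\dim K\ge t$.

(b) This is Mayer's argument. Let $\Sigma_n$ be the part of the sum with $e^n\le|z|<e^{n+1}$. Then $\Sigma_n/n^7$ is unbounded. For each $z$ occurring in $\Sigma_n$, let $\varphi_z$ be the branch sending $\operatorname{Log}b$ to $\operatorname{Log}z$. These branches are distinct, and $\varphi_z'(\operatorname{Log}b)=b/(zf'(z))$.

By (1), $\varphi_z(n)=n+O(\log n)$. So some disc $D(w,1)$ with $w=n+O(\log n)$ contains $\varphi_z(n)$ for a set of $z$ contributing $\gtrsim\Sigma_n/\log^2n$. For large $n$, (1) shows that these $\varphi_z$ are loops at $w$ above $n/2$.

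Koebe's theorem in the half-plane gives $|\varphi_z'(w)|\gtrsim n^{-3}|\varphi_z'(\operatorname{Log}b)|$. Hence $\sum|\varphi_z'(w)|^t\gtrsim \Sigma_n/(n^6\log^2n)$, and (a) applies. ∎

**Proof of Theorem 3.** Suppose $\dim I(f)<t<t'<\operatorname{edim}f$, and fix a large $x$. The nonescaping points whose orbits stay in $\{|z|\ge e^{x+1}\}$ form a set of dimension greater than $t'$. Each such orbit has a finite accumulation point.

By countable stability of dimension, there is $w$ for which the following set has dimension greater than $t'$: the set of $u\in D(w,1)$ such that the orbit of $e^u$ stays in $\{|z|\ge e^{x+1}\}$ and returns infinitely often to $\exp D(w,1)$.

Each such $u$ lies in $g(D(w,1))$ for arbitrarily long loops $g$ at $w$ above $x$. Therefore
$$\sum_p\ \sum_{g\text{ of length }p}|g'(w)|^{t'}=\infty .$$
Since $|g'(w)|\le10^{-p}$, the inner sums with exponent $t$ are unbounded. Lemma 4(a) gives $\dim I(f)\ge t$, a contradiction. ∎

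For upper bounds we use a covering argument of the kind in [AB]. A *Whitney square* of a half-plane is a dyadic square in it whose side equals its distance to the boundary.

**Lemma 5.** *Suppose $f\in\mathcal B$ has one tract, $\varphi$ is a branch, and $t>1$. Suppose $\sum_S(\operatorname{diam}\varphi(S))^t<\infty$, where $S$ runs over all sufficiently large Whitney squares of the right half-plane. Then $\dim I(f)\le t$, and $\dim J(f(\lambda\,\cdot))\le t$ for all small $\lambda\neq0$.*

*Proof.* Let $R$ be large and $\lambda\ne0$. An orbit of $f(\lambda\,\cdot)$ staying in $\{|z|\ge R\}$ has logarithms $w_k$ with $w_{k-1}=\varphi_k(w_k)$, where $\varphi_k=\varphi-\log\lambda+2\pi il_k$. Choose Whitney squares $S_k\ni w_k$.

By (1), $\varphi_k$ maps the doubled square $2S_k$ to a set of bounded diameter, hence into $2S_{k-1}$. Koebe's theorem gives
$$\operatorname{diam}\varphi_1\circ\dots\circ\varphi_p(S_p)\le\operatorname{diam}S_0\prod_{k=1}^p\frac{C\operatorname{diam}\varphi(S_k)}{\operatorname{diam}S_{k-1}}.$$
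Given $S_{k-1}$ and $S_k$, there are $O(\operatorname{diam}S_{k-1})$ possible $l_k$. So, for fixed $S_0$, the sum of the $t$-th powers of these diameters is at most $(\operatorname{diam}S_0)^t\,(C'(\log R)^{1-t})^p$.

For a large $R$ independent of $\lambda$, this tends to $0$. So the points with such orbits have dimension at most $t$. Every escaping orbit eventually stays in $\{|z|\ge R\}$. For small $\lambda$, the disc $D(0,R)$ is mapped into itself and lies in the Fatou set. Both claims follow. ∎

## 3. The function

### Modular notation

Let $j$ be the modular invariant on the upper half-plane $\mathbb H$, normalized by $j(e^{\pi i/3})=0$ and $j(i)=1$. Put $\sigma=j^{1/3}$ and $\omega=e^{2\pi i/3}$.

Classically, the invariance group $\Gamma$ of $\sigma$ has index three in $\mathrm{PSL}_2(\mathbb Z)$, has one cusp, and contains $z\mapsto z+3$. The function $\sigma$ identifies $\mathbb H/\Gamma$ with $\mathbb C$, with cone points of order two at $1,\omega,\omega^2$.

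Each ideal triangle of the Farey tessellation consists of three *kites*, copies of $\{0\le\operatorname{Re}z\le1,\ |z|\ge1,\ |z-1|\ge1\}$. The function $j$ maps the interior of a kite conformally onto $\mathbb C\setminus[0,\infty)$. The Ford circles cut each triangle into a compact *core* and three *corners*, copies of $\{0\le\operatorname{Re}z\le1,\ \operatorname{Im}z\ge1\}$. On the core, $|j|<2$.

Each side of a triangle is mapped by $j$ two-to-one onto $[1,\infty)$. So, preserving $j$ and orientation, we may glue any two sides together. We may also *fold* a side by identifying its two halves.

### The surface

Fix a large constant $\Lambda$, and put $Q_n=\lceil\Lambda e^{|n|/2}\rceil$ for $n\in\mathbb Z$. Let $\Delta_n$ be the ideal polygon whose vertices are the fractions in $[n,n+1]$ with denominator at most $Q_n$. It is a finite union of Farey triangles.

Let $\mathcal F$ be the set of all these vertices. For $v\in\mathcal F\cap[n,n+1)$, write $Q=Q_n$. Let $v^-,v^+$ be its neighbours in $\mathcal F$, and let $q,q^-,q^+$ be the denominators of $v,v^-,v^+$.

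Let $Y$ be the $u$-plane cut along the downward vertical rays from the points $n+\frac12$, and equipped with the function $e^{4\pi iu}$. The strips $k/2\le\operatorname{Re}u\le(k+1)/2$ are kites, so $Y$ also has a core and corners. The two banks of each cut form one side.

Define a surface $X$ in three steps.

1. Glue the cut below $n+\frac12$ to the top side of $\Delta_n$.
2. To the side $(v,v^+)$ attach a *pad*: a chain of $m_v\ge0$ further ideal triangles, each glued to the preceding one along a side. The integers $m_v$ are chosen in Section 4.
3. Fold every remaining free side.

The functions on the pieces define a holomorphic function $j_X$ on $X$. It is a covering over $\mathbb C\setminus\{0,1\}$, and all its zeros are triple. The surface retracts onto the union of the cores, which are contractible and touch in the pattern of a tree. Hence $X$ is simply connected.

The corners glue together to form a single half-plane $T$. This is clear for $Y$ with all its sides folded, and attaching a triangle inserts three consecutive corners into the row.

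Off the pads there is a natural $j$-preserving map $\iota$ to $\mathbb H$. On $\Delta_n$ it is the inclusion. It sends the two kites of $Y$ over $[n,n+1]$ to the kites at $n$ and $n+1$ of the triangle $(n,n+1,\infty)$. It is holomorphic and injective away from the folded sides and the upward rays in $Y$ from the integers.

Let $h=j_X^{1/3}$ be the cube root with $h=\sigma\circ\iota$, and put
$$P(\zeta)=(\zeta+\omega^2)^6,\qquad f=P\circ h .$$
The singular values of $h$ lie in $\{0,1,\omega,\omega^2\}$. Since $P(0)=P(1)=P(\omega)=1$ and $P(\omega^2)=64$, the singular values of $f$ are $0,1,64$. All three are critical values.

### Deformations

Call a Beltrami coefficient $\mu$ *admissible* if it has compact support in $\mathbb C\setminus\{1\}$. Let $\psi$ be the quasiconformal map with coefficient $\mu$ fixing $0$ and $1$. Let $X_\mu$ be $X$ with the complex structure making $f_\mu=\psi\circ f$ holomorphic.

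Put $\nu=(P\circ\sigma)^*\mu$ on $\mathbb H$ and $\nu=0$ elsewhere. This coefficient is $\Gamma$-invariant and is supported in a horizontal strip. Let $W$ be the quasiconformal map with coefficient $\nu$, normalized by $W(0)=0$ and $W(z+3)=W(z)+3$. Then $W(z)-z$ is bounded, and $W\Gamma W^{-1}$ is quasi-Fuchsian. Put
$$\delta(\mu)=\dim W(\mathbb R)\in[1,2).$$

**Theorem 6.** *For suitable $\Lambda$ and $(m_v)$, and every admissible $\mu$, the surface $X_\mu$ is conformally the plane, and the entire function $f_\mu$ satisfies*
$$\dim I(f_\mu)=\delta(\mu).$$
*Moreover, $f_\mu$ satisfies the hypothesis of Lemma 5 for every $t>\delta(\mu)$.*

## 4. An approximate uniformization

We now choose the pads and construct a map to the plane that is conformal outside a thin set. It need not be injective on that set. In this section, implied constants are independent of $v$ and $\Lambda$.

### Choice of the pads

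Write $T=\{\operatorname{Im}w\le0\}$, with corners over the intervals between consecutive integers, so that $j_X=j(i-w)$.

From left to right, each $v\in\mathcal F$ contributes the
$$k_v=(q^-+q^+)/q$$
corners at $v$, followed by the $3m_v$ corners of its pad. For integer $v$, this count includes two corners from $Y$. Let $[b_v,b_{v^+}]$ be the interval occupied by these $k_v+3m_v$ corners.

On the half-strip $T_v$ below $[b_v,b_v+k_v]$,
$$\iota(w)=v+\frac1{q^2(w-c_v)},\qquad c_v=b_v+\frac{q^-}{q}+i.\tag{2}$$
The top edge of $T_v$ is mapped to the arc of the Ford circle at $v$ between the tangency points $\tau_v$ and $\tau_{v^+}$, where
$$\tau_v=v+\frac{-q^-/q+i}{q^2+(q^-)^2},\qquad \tau_{v^+}=v+\frac{q^+/q+i}{q^2+(q^+)^2}.$$

Put $x_v=\operatorname{Re}\tau_v$ and $\ell_v=1/(qQ)$. Consecutive Farey fractions satisfy $q+q^\pm\asymp Q$, and $k_v\ge1$. Hence
$$k_v\asymp Q/q,\qquad x_v<v<x_{v^+},\qquad x_{v^+}-x_v\asymp\ell_v\asymp k_vQ^{-2},\qquad \operatorname{Im}\tau_v\asymp Q^{-2}.\tag{3}$$

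Let $N=A\Lambda^2$. By (3), $N(\sinh x_{v^+}-\sinh x_v)\asymp Ak_v$. Fix $A$ so large that this quantity is at least $k_v+6$. Choose integers $b_v$ with
$$|b_v-N\sinh x_v|\le3,\qquad b_{v^+}\equiv b_v+k_v\pmod 3 .$$
Define $m_v=(b_{v^+}-b_v-k_v)/3\ge0$. Then $b_{v^+}-b_v\asymp k_v$.

### The pieces

Let $Z(w)=\operatorname{arsinh}(w/N)$ be the principal branch on $T$ slit downward from $-iN$. It takes values in $-\pi/2\le\operatorname{Im}z\le0$. Put
$$R_v=[b_v,b_{v^+}]\times[-k_v,0],\qquad G_v=\{w\in T:|w-c_v|<\varepsilon k_v\},\qquad B_v=R_v\setminus G_v.$$

If $G_v\neq\emptyset$, then $k_v>1/\varepsilon$. For small $\varepsilon$ this forces $q^\pm/q\asymp k_v$. So we can fix $\varepsilon$ such that $G_v\subset T_v\cap R_v$, at distance at least $\varepsilon k_v$ from the vertical sides of $T_v$ and the bottom of $R_v$.

Since $k_v\lesssim Q$ and $N\cosh x_v\asymp Q^2$, for large $\Lambda$ the rectangles $R_v$ avoid the slit, and
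$$|Z'|\asymp Q^{-2}\text{ within distance }10k_v\text{ of }R_v,\qquad |\iota'|\lesssim Q^{-2}\text{ on }T_v\setminus G_v.\tag{4}$$

The set $Y_0=\{u\in Y:\operatorname{Im}u\ge-1\}$ contains the core of $Y$. Its intersection with $T$ lies within bounded distance of the points $c_n$, $n\in\mathbb Z$. For large $\Lambda$ it therefore lies in $\bigcup_nG_n$.

Choose a smooth $1$-periodic function $\chi$ on the $u$-plane, with values in $[0,1]$, such that:

* $\chi=1$ near the cuts and near $\{\operatorname{Im}u\le-1\}$;
* $\chi=0$ near the upward rays from the integers and near $\{\operatorname{Im}u\ge1\}$.

### The map

Define $\Pi$ by:

* $\Pi=\chi\iota+(1-\chi)(u+2i)$ on $Y_0$;
* $\Pi=\iota$ on the cores in the polygons $\Delta_n$ and on the sets $G_v\setminus Y_0$;
* $\Pi=\tau_{v^+}$ on the cores in the pad at $(v,v^+)$;
* $\Pi=Z$ on $T\setminus\bigcup R_v$.

It remains to define $\Pi$ on $B_v$. Its values on the top boundary of $B_v$, including the circular arc, are already determined. On the bottom, and on the vertical sides below depth $1$, use $Z$. On the two remaining unit segments, interpolate linearly.

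By (3), (4) and the choice of $b_v$, we have $|\tau_v-Z(b_v-i)|\lesssim Q^{-2}$. So the boundary map is continuous and has speed $O(Q^{-2})$. Any two points of $\partial B_v$ are joined in $\partial B_v$ by an arc of length comparable to their distance. Thus the boundary map is $O(Q^{-2})$-Lipschitz, and Kirszbraun's theorem extends it to $B_v$ with the same constant. Consequently
$$\Pi(B_v)\subset D(v,C\ell_v),\qquad\int_{B_v}\|D\Pi\|^2\lesssim\ell_v^2.\tag{5}$$

To remove the jump along the slit, let $\tilde X$ be the double cover of $X$ branched at $w=-iN$. It consists of two copies of $X$ glued crosswise along the slit, and it is simply connected. Use $\Pi$ on the first sheet and $-\pi i-\Pi$ on the second. Since $\sinh(-\pi i-z)=\sinh z$, these fit together conformally along the slit.

The resulting map $\Pi:\tilde X\to\mathbb C$ is continuous and proper. It is locally Lipschitz off a discrete set and has locally finite Dirichlet integral, so it lies in $W^{1,2}_{\rm loc}$.

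The *irregular part* of $\tilde X$ consists of the sets $B_v$, the cores of the pads, and the strip $\{|\operatorname{Im}u|\le1\}\subset Y$, on both sheets. The rest is the *regular part*.

On the regular part, $\Pi$ is conformal and injective. Indeed, on the first sheet the formulas $Z$, $\iota$ and $u+2i$ have their images in $-\pi/2\le\operatorname{Im}z<0$, in $0<\operatorname{Im}z\le1$, and in $\operatorname{Im}z>3$, respectively.

Fix $\Lambda$ large, and fix $c\in(0,\frac14)$ such that $\iota(Y_0)$ and $\Pi(Y_0)$ lie in $\{\operatorname{Im}z\ge2c\}$.

## 5. Comparison with the true uniformization

Fix an admissible $\mu$. Constants may now depend on $\mu$. For large constants $C_0$ and then $C_1$, put
$$r_v=C_0\ell_v,\qquad D_v=D(v,r_v).$$
The *cells* are the discs $2D_v$ and the boxes $\{|\operatorname{Re}z-n|\le C_1,\ c\le|\operatorname{Im}z|\le C_1\}$, $n\in\mathbb Z$.

Let $V$ be a quasiconformal map of $\mathbb C$ fixing $0$, with coefficient $0$ on the cells and $\nu$ elsewhere. It is conformal on each $2D_v$, on $\{\operatorname{Im}z>c\}$ and on $\{\operatorname{Im}z<0\}$. Put $\Psi=V\circ\Pi:\tilde X_\mu\to\mathbb C$.

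**Lemma 7.** *For every Borel function $\rho\ge0$, with $\|\cdot\|$ the operator norm,*
$$\int_{\tilde X_\mu}(\rho\circ\Psi)^2\|D\Psi\|^2\le\int_{\mathbb C}\rho^2+C\sum_{\text{cells }\Omega}\Big(\sup_{V(\Omega)}\rho\Big)^2(\operatorname{diam}V(\Omega))^2.\tag{6}$$
*The same holds for $V\circ W^{-1}:\mathbb C\to\mathbb C$ in place of $\Psi$. It also holds for $W\circ V^{-1}$, with $W(\Omega)$ on the right.*

*Proof.* On the regular part, $\Psi$ is injective with bounded dilatation. It is conformal almost everywhere on the regular points that $\Pi$ maps outside the cells, for the following reasons.

* Where $\Pi=\iota$, we have $f^*\mu=\Pi^*\nu$.
* On $Y$, $f\to1$ as $\operatorname{Im}u\to+\infty$, so $f^*\mu$ vanishes for large $\operatorname{Im}u$.
* On $T$, $f^*\mu$ vanishes below a fixed depth, and $Z$ maps the points above that depth into $\bigcup D_v$.
* The second sheet is mapped into the boxes, except where $\operatorname{Im}u$ is large.

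These points contribute at most $\int\rho^2$. The regular points mapped into a cell $\Omega$ have Dirichlet integral $\lesssim\operatorname{area}V(\Omega)$.

By (5) and Koebe's theorem on $2D_v$, the Dirichlet integral of $\Psi$ over the first-sheet copy of $B_v$ is $\lesssim(\operatorname{diam}V(D_v))^2$.

The rest of the irregular part, apart from cores on which $\Pi$ is constant, splits into pieces indexed by $n$. The $n$-th piece is mapped into the $n$-th box, at height $|\operatorname{Im}z|\ge2c$, and $\Pi$ has Dirichlet integral $O(1)$ on it. This uses periodicity on $Y$ and $\sum_{v\in[n,n+1]}\ell_v^2\lesssim1$. Koebe's theorem applies again, and (6) follows.

The other two maps are quasiconformal homeomorphisms whose dilatation is supported on the images of the cells, so only the argument for the regular part is needed. ∎

For $a\in\mathbb R$, put
$$\varrho(a)=\max_{v\in\mathcal F}\,(4r_v-|v-a|).$$
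Call $(a,r)$ *clear* if $r\ge\varrho(a)$. For $U\in\{V,W\}$, write $d_U(a,r)=\operatorname{diam}U(D(a,r))$.

The next lemma bounds the error term in (6). It rests on the fact that fractions with small denominators are far apart.

**Lemma 8.** *Uniformly over clear pairs $(a,r)$,*
$$\sum_{\text{cells }\Omega}\left(\frac{\operatorname{diam}U(\Omega)}{\operatorname{dist}(U(\Omega),U(a))+d_U(a,r)}\right)^2\lesssim1 .$$

*Proof.* Put $s_k=2^kr$ for $k\ge0$. Let the $k$-th group consist of those $v$ with $s_k\le|v-a|+r<2s_k$. Let $\theta_k$ be the maximum of $r_v/s_k$ over this group, or $0$ if it is empty.

Clearness gives $4r_v\le|v-a|+r$. So by quasisymmetry, the denominators in the $k$-th group are $\gtrsim d_U(a,s_k)$.

The squares with bases $[x_v,x_{v^+}]$ have disjoint interiors, and their $U$-images have area $\asymp(\operatorname{diam}U(2D_v))^2$. Those in the $k$-th group lie in $D(a,Cs_k)$ and have total area $\lesssim\theta_ks_k^2$. By area distortion, the group contributes $\lesssim\theta_k^\kappa$ for some fixed $\kappa>0$.

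For $s_k\ge1$ we have $\theta_k\lesssim1/s_k$, so these groups have bounded total contribution. The boxes are handled in the same way: they occur only at scales $s_k\gtrsim1$, have bounded overlap, and have total area $O(s_k)$ at scale $s_k$.

For $s_k<1$, all the relevant $v$ have comparable $Q$. Since $a$ lies in some $[x_v,x_{v^+}]\subset D_v$, we have $r\gtrsim Q^{-2}$. Let $k<k'$ be two such indices, with maxima attained at $v,v'$ with denominators $q,q'$. Then $1/(qq')\le|v-v'|\lesssim s_{k'}$, so
$$\theta_k\theta_{k'}\asymp\frac1{qq'Q^2s_ks_{k'}}\lesssim\frac1{Q^2s_k}\lesssim2^{-k}.$$
Among any $m+2$ indices, two are at least $m$. Hence the $(m+2)$-th largest of these $\theta_k$ is $O(2^{-m/2})$, and $\sum\theta_k^\kappa\lesssim1$. ∎

Apply (6) with $\rho(\zeta)=1/|\zeta|$ on $R<|\zeta|<Re^L$, where $R$ is large and fixed, and $\rho=0$ elsewhere. By Lemma 8 with $a=0$, the curves joining a fixed disc in $\tilde X_\mu$ to infinity have modulus at most $(2\pi L+C)/L^2$. Letting $L\to\infty$ shows that $\tilde X_\mu$ is parabolic.

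Identify $\tilde X_\mu$ with the $\xi$-plane so that the deck involution is $\xi\mapsto-\xi$. Then $\xi^2$ identifies $X_\mu$ with $\mathbb C$. Thus $f_\mu$ is a transcendental entire function with one tract, quasiconformally equivalent to $f=f_0$.

**Lemma 9.** *Let $(a,r)$ be clear, with $r$ bounded above and $|a|$ sufficiently large.*

(a) *If $E\subset\tilde X_\mu=\mathbb C$ is a continuum, $\Pi(E)\subset D(a,r)$ and $\xi\in E$, then*
$$\operatorname{diam}E/|\xi|\lesssim d_W(a,r)/|a|.$$

(b) *Fix $\eta\in(0,1)$ and put $z=a+ir$. Suppose $E=\Pi^{-1}(\overline D(z,\eta r))$ lies in the regular part and is mapped homeomorphically onto this disc. Let $\xi=\Pi^{-1}(z)$. Then*
$$|\xi|\le|a|^C,\qquad \operatorname{diam}E/|\xi|\ge|a|^{-C}d_W(a,r).$$

*Proof.* (a) Fix a curve $F$ from $0$ to $\infty$ in $\tilde X_\mu$ whose $\Pi$-image eventually follows the positive imaginary axis. By quasisymmetry, $\operatorname{dist}(V(a),\Psi(F))\ge c'|V(a)|$ for some $c'>0$. Put $L=\log(c'|V(a)|/d_V(a,r))$, which is large when $|a|$ is.

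Use $\rho(\zeta)=1/|\zeta-V(a)|$ on the annulus $d_V(a,r)<|\zeta-V(a)|<c'|V(a)|$. By Lemmas 7 and 8, the curves joining $E$ to $F$ have modulus at most $(2\pi L+C)/L^2$.

By Teichmüller's extremal ring theorem, this modulus is at least $2\pi/\log(16+32|\xi|/\operatorname{diam}E)$. Hence $\log(|\xi|/\operatorname{diam}E)\ge L-C$, that is,
$$\operatorname{diam}E/|\xi|\lesssim d_V(a,r)/|V(a)|.\tag{7}$$

The same argument applies to $V\circ W^{-1}$, with $E=W(\overline D(a,r))$ and $F=W(i[0,\infty))$. It also applies with $V$ and $W$ interchanged. Therefore
$$d_V(a,r)/|V(a)|\asymp d_W(a,r)/|W(a)|\asymp d_W(a,r)/|a|.\tag{8}$$
This proves (a).

(b) Fix a closed disc $E_*$ high up in the first-sheet copy of $Y$, with centre $\xi_*$. Put $\alpha=\Psi(\xi)$ and $\beta=\Psi(\xi_*)$. Then $|\alpha|\asymp|V(a)|$. Also $|\xi|$ is large, and $\operatorname{diam}E\ll|\xi|$ by (a).

Let
$$\rho(\zeta)=\frac{|\alpha-\beta|}{|\zeta-\alpha||\zeta-\beta|}$$
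outside $\Psi(E\cup E_*)$, and $\rho=0$ on that set. By Lemma 8, applied at $(a,r)$ and at a fixed clear pair $(0,r_*)$, the right side of (6) is at most
$$2\pi\log\big(|\alpha|^2/d_V(a,r)\big)+C.$$

Consider the circles $\{\zeta:|\zeta-\xi|=s|\zeta-\xi_*|\}$ with $C\operatorname{diam}E/|\xi|<s<|\xi|/C$. They separate $E$ from $E_*$, and their family has modulus $\frac1{2\pi}\log(|\xi|^2/\operatorname{diam}E)-O(1)$.

The map $\Psi$ takes the values $\alpha,\beta$ only at $\xi,\xi_*$, with local degree one. So along the image of each circle, the argument of $(\zeta-\alpha)/(\zeta-\beta)$ changes by $\pm2\pi$. These images avoid $\Psi(E\cup E_*)$, and thus have $\rho$-length at least $2\pi$. It follows that
$$|\xi|^2/\operatorname{diam}E\lesssim|\alpha|^2/d_V(a,r),\qquad\text{that is,}\qquad \frac{\operatorname{diam}E}{|\xi|}\gtrsim\frac{|\xi|}{|\alpha|}\cdot\frac{d_V(a,r)}{|\alpha|}.$$

Comparison with (7) for $(a,2r)$ gives $|\xi|\lesssim|\alpha|$. Quasiconformality of $V$ gives $|\alpha|\le|a|^C$. Both claims now follow from (8) and $|\xi|\ge1$. ∎

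## 6. Proof of Theorem 6

Write $\delta=\delta(\mu)$ and $d=d_W$. For a non-elementary geometrically finite Kleinian group, the Hausdorff and box dimensions of the limit set both equal the exponent of convergence of the Poincaré series [Su, SU]. We apply this to $W\Gamma W^{-1}$.

**Lemma 10.**

(a) *If $t>\delta$, then $\sum_I(\operatorname{diam}W(I))^t\lesssim1$ uniformly in $n$, where $I$ runs over the dyadic subintervals of $[n,n+1]$.*

(b) *If $t>\delta$, then $\sum_{v\in\mathcal F\cap[n,n+1)}k_v\,d(v,r_v)^t\lesssim1$ uniformly in $n$.*

(c) *If $\frac12<t<\delta$ and $z_1\in\mathbb H$, there are $\epsilon>0$ and arbitrarily small $y>0$ such that*
$$\sum_{z\in\Gamma z_1,\ 0\le\operatorname{Re}z<3,\ y\le\operatorname{Im}z\le c}d(\operatorname{Re}z,\operatorname{Im}z)^t\ge y^{-\epsilon}.$$

*Proof.* (a) The $W$-images of the Whitney squares over the intervals $I$ have disjoint interiors. Each contains a disc of radius $\asymp\operatorname{diam}W(I)$, at comparable distance from $W(I)$. So for any $t'>\delta$, the number of $I$ with $\operatorname{diam}W(I)\asymp2^{-k}$ is $O(2^{kt'})$. Take $t'<t$ and sum. Periodicity gives uniformity in $n$.

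(b) Since $\Gamma$ has one cusp, some $\gamma\in\Gamma$ has the form $\gamma(\zeta)=v-1/(q^2(\zeta-\zeta_0))$ with $\zeta_0$ real. As $W\gamma W^{-1}$ is Möbius,
$$W(\gamma\zeta)-W(v)=\frac{\alpha_v}{W(\zeta)-W(\zeta_0)}$$
for a constant $\alpha_v$. Periodicity and the boundedness of $W(\zeta)-\zeta$ give $|W(\zeta)-W(\zeta_0)|\asymp|\zeta-\zeta_0|$ for $|\zeta-\zeta_0|\ge1$.

Hence $|W(z)-W(v)|\asymp|\alpha_v|q^2|z-v|$ for $|z-v|\le q^{-2}$. By (3) and quasisymmetry,
$$d(v,r_v)\asymp k_v^{-1}d(v,q^{-2}).$$
Fractions with denominators comparable to $q$ are $\gtrsim q^{-2}$ apart, so (a) bounds $\sum_vd(v,q^{-2})^t$. Since $k_v^{1-t}\le1$, (b) follows.

(c) Take $t'\in(t,\delta)$. By Koebe's theorem, the spherical derivative of $W\gamma W^{-1}$ at $W(z_1)$ is comparable to $d(\operatorname{Re}z,\operatorname{Im}z)/(1+|z|^2)$, where $z=\gamma z_1$.

The Poincaré series diverges at $t'$. By periodicity and $2t'>1$, the sum of $d(\operatorname{Re}z,\operatorname{Im}z)^{t'}$ over the orbit points with $0\le\operatorname{Re}z<3$ diverges. Only finitely many of these points have $\operatorname{Im}z>c$.

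Now $d(a,y)\lesssim y^\beta$ for some $\beta>0$. If (c) failed for some $0<\epsilon<\beta(t'-t)$, summing over dyadic ranges of $\operatorname{Im}z$ would show that this series converges. ∎

### The upper bound

Let $t>\delta$. Since $\psi$ is conformal near infinity, $\log f_\mu=4\pi iw+O(1)$ deep in $T$. So each square in Lemma 5 corresponds to a set covered by boundedly many Whitney squares $S$ of $T$, and each $S$ is used boundedly often.

View these $S$, of side at least $1$, on the first sheet of $\tilde X_\mu$, and choose $\xi_S\in S$. It suffices to prove
$$\sum_S\big(\operatorname{diam}_\xi S/|\xi_S|\big)^t<\infty.\tag{9}$$
Here and below we may omit finitely many squares.

Put $S^*=\iota(S)$ if $S$ lies in some $G_v$, and $S^*=Z(S)$ otherwise. The sets $S^*$ have disjoint interiors. By the formulas for $\iota$ and $Z$, each has diameter comparable to its distance from $\mathbb R$ and contains a disc of comparable size. This size is $\lesssim1$ and $\gtrsim Q^{-2}$, with $Q$ taken at the location of $S^*$.

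Choose a dyadic interval $I(S)$, of length at most $1$, whose length and distance from $S^*$ are comparable to $\operatorname{diam}S^*$. Each interval is chosen boundedly often. Take $a\in I(S)$ and put $r=\max(|I(S)|,\varrho(a))$. We claim that
$$\Pi(S)\subset D(a,Cr).\tag{10}$$

This is immediate if $\Pi(S)=S^*$. If $S$ meets $Y_0$, then $|I(S)|\asymp1$ and (10) also holds.

In the remaining case $S$ meets some $B_v$, so its side is at most $k_v$. If $S$ also meets some $G_{v'}$, then $|w-c_{v'}|\asymp k_{v'}$ throughout $S$, because $S\not\subset G_{v'}$. So $\Pi$ is $O(Q^{-2})$-Lipschitz on $S$, by (2), (4) and the construction. Thus $\Pi(S)$ and $Z(S)$ lie in $D(v,C\ell_v)$, with $C$ independent of $C_0$. For large $C_0$ we get $a\in D_v$, so $r\ge3r_v$, and (10) follows.

By Lemma 9(a), the term of (9) belonging to $S$ is $\lesssim(d(a,r)/|a|)^t$. There are two cases.

* If $r=|I(S)|$, this is $\lesssim(\operatorname{diam}W(I(S))/|a|)^t$.
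* Otherwise, assign $S$ to a fraction $v$ attaining the maximum in $\varrho(a)$. Then $I(S)\subset8D_v$, and the term is $\lesssim(d(v,r_v)/|v|)^t$. The disc $8D_v$ contains $O(Q^2\ell_v)=O(k_v)$ dyadic intervals of length $\gtrsim Q^{-2}$. So $O(k_v)$ squares are assigned to $v$.

By Lemma 10(a) and (b), the sum (9) is $\lesssim\sum_{n\ne0}|n|^{-t}<\infty$. Lemma 5 now gives $\dim I(f_\mu)\le\delta$.

### The lower bound

Let $\frac12<t<\delta$. Choose $z_1\in\mathbb H$ so that $b=\psi(P(\sigma(z_1)))$ satisfies $|b|>2e^{x_0}$, where $x_0$ is the constant of Section 2 for $f_\mu$. By $\Gamma$-invariance there is $\eta\in(0,\frac12)$ such that $\psi\circ P\circ\sigma$ maps $\overline D(z,\eta\operatorname{Im}z)$ into $D(b,|b|/4)$ for every $z\in\Gamma z_1$.

Let $n$ be a large multiple of $3$, and let $C_2$ be a large constant. Consider $z\in\Gamma z_1$ with
$$n\le\operatorname{Re}z<n+3,\qquad C_2/Q_n\le\operatorname{Im}z\le c.$$
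Near $z$, the following sets all have height $O(1/Q_n)$: the discs $D_v$, the lower sides of the polygons, and, by (2), the sets $\iota(T_v\setminus G_v)$. The disc $\overline D(z,\eta\operatorname{Im}z)$ lies above these sets and below height $2c$.

Therefore $(\operatorname{Re}z,\operatorname{Im}z)$ is clear. The full preimage $E$ of the disc lies in the regular part of the first sheet, where $\Pi=\iota$ maps it homeomorphically onto the disc. So Lemma 9(b) applies.

With $\xi=\Pi^{-1}(z)$, the point $\zeta=\xi^2$ satisfies $f_\mu(\zeta)=b$ and $|\zeta|\le n^C$. Distinct $z$ give distinct $\zeta$. Koebe's theorem for the inverse branch of $f_\mu$ on $D(b,|b|/2)$ gives
$$|\zeta f_\mu'(\zeta)|^{-1}\gtrsim\operatorname{diam}E/|\xi|\ge n^{-C}d(\operatorname{Re}z,\operatorname{Im}z).$$

Take a small $y$ from Lemma 10(c). Let $n$ be the least positive multiple of $3$ with $C_2/Q_n\le y$, so that $n\asymp\log(1/y)$. By periodicity,
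$$\sum_{f_\mu(\zeta)=b,\ |\zeta|\le n^C}|\zeta f_\mu'(\zeta)|^{-t}\gtrsim n^{-Ct}y^{-\epsilon}.$$
The right side grows exponentially in $n$, so Lemma 4(b) gives $\dim I(f_\mu)\ge t$. This proves Theorem 6. ∎

## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Suppose $\psi\circ f=g\circ\Phi$. After an affine change, $\psi$ fixes $0$ and $1$. It is isotopic relative to $\{0,1,64,\infty\}$ to a quasiconformal map that is conformal near $1$ and $\infty$. Lifting the isotopy, as in [EL, §3], shows that $g$ is affinely equivalent to some $f_\mu$ with $\mu$ admissible. By affine invariance and Theorem 6, it remains to show that $\delta(\mu)$ takes every value in $[1,2)$.

We have $\delta(0)=1$, and $s\mapsto\delta(s\mu)$ is continuous on $[0,1]$ by quasiconformal distortion of dimension. So it suffices to prove $\sup_\mu\delta(\mu)=2$.

The groups $W\Gamma W^{-1}$ lie in the Bers slice of $\Gamma$, which is the Teichmüller space of $\mathbb C\setminus\{1,\omega,\omega^2\}$. Its boundary contains totally degenerate groups [B]. By Bishop and Jones [BJ], their limit sets have dimension $2$, and the dimension of the limit set is lower semicontinuous under algebraic convergence of finitely generated Kleinian groups. Hence the dimension has supremum $2$ on the slice. It is continuous there, so we need only show that admissible coefficients give a dense subset.

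A point of this Teichmüller space is obtained by fixing $1,\omega$ and moving $\omega^2$ along a path $\beta(s)$ in $\mathbb C\setminus\{1,\omega\}$. Smooth paths avoiding the finite set $P^{-1}(\{0,1\})$ give a dense set of points.

For such a path, choose a smooth compactly supported isotopy $\psi_s$ of $\mathbb C\setminus\{0,1\}$ with $\psi_0=\mathrm{id}$ and $\psi_s(64)=P(\beta(s))$. Its lift under $P$ fixes $1,\omega$ and moves $\omega^2$ along $\beta$. The coefficient $\mu$ of $\psi_1$ is admissible, and $\nu=\sigma^*P^*\mu$ represents the given point. ∎

**Proof of Theorem 2.** Given $d\in(1,2)$, choose an admissible $\mu$ with $\delta(\mu)>d$. With normalized solutions of the Beltrami equations, $f_{s\mu}$ is a holomorphic family for $s$ in a complex neighbourhood of $[0,1]$. Put $g_s(z)=f_{s\mu}(\lambda z)$.

For small $\lambda$, every $g_s$ with $s$ near $[0,1]$ maps a fixed disc containing its singular values compactly into itself. So these maps are hyperbolic. By Theorem 6 and Lemma 5, we may also assume $\dim J(g_0)<d$. On the other hand,
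$$\dim J(g_1)\ge\dim I(g_1)=\delta(\mu)>d.$$

In a holomorphic family of quasiconformally equivalent hyperbolic functions in $\mathcal S$, the Julia sets locally move holomorphically ($J$-stability, [EL]). Hence $\dim J(g_s)$ is continuous in $s$, and it equals $d$ for some $s\in(0,1)$.

Finally, $J(e^z)=\mathbb C$, and $\dim J(g)>1$ for every $g\in\mathcal B$ [S1]. So the dimensions occurring in $\mathcal S$ are exactly $(1,2]$. ∎
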